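\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Gravitational binding of multimonopoles]{Newtonian limit and gravitational binding of multimonopoles for Einstein-Yang-Mills-Higgs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Einstein-Yang-Mills-Higgs; Bogomolny equation; Newtonian limit; multimonopole; ADM mass}

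\begin{document}

\begin{abstract}
We study static solutions of the $SU(2)$ Einstein-Yang-Mills-Higgs equations (EYMH) whose Newtonian limit solves the Bogomolny equation (BPS). An existence proof has been available for magnetic charge one, where the solution is spherically symmetric. We prove that gravity binds monopoles of every charge $k$. If the gravitational coupling is small and the Higgs self-coupling is zero or small enough, there is a smooth asymptotically flat solution of charge $k$. It is stable in the sense of the second variation of the ADM mass, it is strictly lighter than its separated constituents, and for $k\ge2$ it is not spherically symmetric. No symmetry is imposed. The Newtonian limit minimizes the gravitational self-energy on the noncompact moduli space of BPS monopoles, and we show that this minimum is always attained.
\end{abstract}

\maketitle

\section{Introduction}
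The $SU(2)$ Einstein-Yang-Mills-Higgs equations for a Lorentzian metric $\mathbf g$, a connection $A$ and an adjoint Higgs field $\Phi$ are
\begin{equation}\tag{EYMH}
\left\{\begin{aligned}
&\Ric_{\alpha\beta}-\tfrac12R\,\mathbf g_{\alpha\beta}
=\kappa\big(\langle F_{\alpha\gamma},F_\beta{}^\gamma\rangle+\langle D_\alpha\Phi,D_\beta\Phi\rangle-\cL\,\mathbf g_{\alpha\beta}\big),\\
&D^\alpha F_{\alpha\beta}=[\Phi,D_\beta\Phi],\qquad D^\alpha D_\alpha\Phi=-\lambda(1-|\Phi|^2)\Phi,
\end{aligned}\right.\quad\text{in }\R^{1+3},
\end{equation}
where
\[
\cL=\tfrac14\langle F_{\alpha\beta},F^{\alpha\beta}\rangle+\tfrac12\langle D_\alpha\Phi,D^\alpha\Phi\rangle+\tfrac\lambda4(1-|\Phi|^2)^2 .
\]
We identify $\mathfrak{su}(2)$ with $\mathfrak g=(\R^3,\times)$. The covariant derivative is $D=\nabla+[A,\cdot\,]$, and $F$ is its curvature. The constant $\lambda\ge0$ is the Higgs self-coupling. The constant $\kappa>0$ is $8\pi G/c^4$, measured in the units set by the vacuum value of $\Phi$.

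We look for static solutions. Thus $\mathbf g=-N^2dt^2+g$, $A_0=0$, and $N,g,A,\Phi$ do not depend on $t$. Then $\cL$ is the energy density, and the scalar curvature of $g$ satisfies the constraint
\begin{equation}\label{constraint}
R_g=2\kappa\cL\quad\text{in }\R^3.
\end{equation}
Let $g_0$ be the Euclidean metric. We call a solution \emph{asymptotically flat} if $N-1$, $g-g_0$ and $1-|\Phi|$ tend to zero at infinity, $\nabla N,\nabla g\in H^3(\R^3)$, and $\cL\in L^1(\R^3)$. Such a solution has a finite ADM mass $m$ (see Section \ref{sec-EYMH}), and its energy is $8\pi m/\kappa$. Its magnetic charge $k$ is the degree of $\Phi/|\Phi|$ at infinity, with the sign convention under which the solutions of (BPS) below have $k\geq0$.

In the Newtonian limit $\kappa\to0$ with $\lambda=0$, the spacetime becomes flat. The fields of least energy with charge $k$ then solve the Bogomolny equation
\begin{equation}\tag{BPS}
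*F=D\Phi\quad\text{in }\R^3,\qquad \lim_{|x|\to\infty}|\Phi|=1,\qquad\int_{\R^3}|D\Phi|^2dx=4\pi k .
\end{equation}
We write $\cM_k$ for the set of its smooth solutions and call them monopoles.

The existence theory for (BPS) is well understood. Prasad and Sommerfield \cite{PS} found the solution with $k=1$, and Taubes \cite{JT} constructed solutions for every $k$. Modulo gauge, $\cM_k$ is a noncompact manifold of dimension $4k-1$; see \cite{T,AH}. Its ends describe clusters of lower charge drifting apart. They do so at no cost in energy, because the magnetic repulsion is cancelled by the attraction of the massless Higgs field \cite{M}.

Much less has been proved for (EYMH). We recall the following results.
\begin{enumerate}[(i)]
\item ($k=1$) Spherically symmetric solutions were computed by Lee, Nair and Weinberg \cite{LNW} and by Breitenlohner, Forg\'acs and Maison \cite{BFM}. Oliynyk \cite{O} proved their existence for $\lambda=0$ and small $\kappa$, by the implicit function theorem in the spherically symmetric class.
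\item ($k\ge2$) Hartmann, Kleihaus and Kunz \cite{HKK1,HKK2} computed axially symmetric solutions of low charge. For zero and small $\lambda$, they observed that the mass per unit charge is below the mass of the unit monopole.
\item (large $k$) Bolognesi \cite{Bo} studied the coupling to gravity in the magnetic bag approximation.
\end{enumerate}
Multimonopoles are also known in supergravity models, where additional fields keep the forces in exact balance \cite{G}. Static black holes without spherical symmetry have been studied perturbatively and numerically in related theories; see \cite{RW,GV} and the survey \cite{CCH}. To our knowledge, no existence theorem for globally regular static solutions of (EYMH) with $k\geq2$ has been published. This leads to the following problem.
\\ \\
{\bf Question:} Does gravity bind $k$ monopoles into a stable static solution of (EYMH), for every $k$?
\\ \\
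We answer it affirmatively for weak gravity. Stability is meant in the following sense. An \emph{admissible variation} of a static solution is a curve $(g_\tau,A_\tau,\Phi_\tau)$ which passes through it at $\tau=0$, is $C^2$ in the spaces of Section \ref{sec-prem}, and satisfies
\begin{equation}\label{adm}
R_{g_\tau}\in L^1,\qquad R_{g_\tau}\ge2\kappa\cL(g_\tau,A_\tau,\Phi_\tau)\qquad\text{for small }|\tau| .
\end{equation}
By the Hamiltonian constraint, the inequality holds for all maximal initial data of (EYMH), with equality for time-symmetric data. The solution is \emph{stable} if $m(g_\tau)\ge m(g)-o(\tau^2)$ along every admissible variation. This is the usual energy criterion; compare \cite{SW}.

\begin{thm}[Existence of stable bound multimonopoles]\label{thm1}
For every integer $k\ge1$ there is $\delta_k>0$ with the following property. If
\[
0<\kappa\le\delta_k\qquad\text{and}\qquad0\le\lambda\le\delta_k\kappa^2,
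\]
then \textup{(EYMH)} has a smooth, static, asymptotically flat solution on $\R\times\R^3$ of charge $k$ such that:
\begin{enumerate}[$(i)$]
\item It is stable.
\item Its ADM mass $m_k$ satisfies $m_k<m_{k_1}+\dots+m_{k_j}$ for every partition $k=k_1+\dots+k_j$ with $j\ge2$. Here $m_{k_i}$ is the mass of the solution of charge $k_i$ with the same $\kappa$ and $\lambda$.
\item If $k\ge2$, the space of Killing fields of $g$ has dimension at most one. In particular, $g$ is not spherically symmetric.
\end{enumerate}
\end{thm}

The second theorem identifies the monopoles that gravity selects. For $u=(A,\Phi)\in\cM_k$ with energy density $\rho=|D\Phi|^2$, we define
\[
W(u)=-\frac1{16\pi}\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy,\qquad
U(u)=\int_{\R^3}\big|[\Phi,D\Phi]\big|^2dx,\qquad U_k=\inf_{\cM_k}U .
\]
The Newtonian self-energy of $u$ is $\kappa W(u)$. We shall see that
\begin{equation}\label{identity}
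W(u)=-\frac{\pi k}{3}+\frac1{12}U(u).
\end{equation}

\begin{thm}[Minimizers of the self-energy and Newtonian limit]\label{thm2}
Let $k\ge1$.
\begin{enumerate}[$(i)$]
\item The infimum $U_k$ is positive and attained. Moreover, $U_k<U_l+U_{k-l}$ for $1\le l<k$.
\item The solutions of Theorem \ref{thm1} satisfy
\[
\frac{8\pi}{\kappa}m_k=4\pi k-\frac{\kappa}{12}(4\pi k-U_k)+O(\kappa^{3/2}+\lambda^{1/2}).
\]
\item Let $\kappa\to0$ and $\lambda/\kappa^2\to0$. Up to translations, gauge transformations and a subsequence, $(A,\Phi)$ converges to a minimizer $u_\infty=(A_\infty,\Phi_\infty)$ of $W$ on $\cM_k$, and
\[
g\to g_0,\qquad \frac{N-1}{\kappa}\to-\frac14(1-|\Phi_\infty|^2).
\]
The convergence holds in the spaces $X_{u_\infty}$ and $Y$ of Section \ref{sec-prem}.
\end{enumerate}
\end{thm}

The guiding idea comes from Jin and Seok \cite{JS}, who treat the nonrelativistic limit of the Maxwell-Klein-Gordon equations, building on Byeon and Jeanjean \cite{BJ}. They do not try to continue one nondegenerate solution, nor to minimize the relativistic functional globally. Instead they work near the whole set of minimizers of the limit problem, and use its compactness and the convergence of energy levels. This suits our problem, because the minimizers of $W$ are not known explicitly and may be degenerate. We replace their deformation flow by a finite-dimensional reduction, in the spirit of \cite{AB}. The proof has four steps:
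\begin{enumerate}[1.]
\item Strict subadditivity of $U_k$, and compactness of the low sublevel sets of $U$;
\item Solution of a penalized form of (EYMH) near every monopole $u$ in such a set, with energy $4\pi k+\kappa W(u)+O(\kappa^{3/2}+\lambda^{1/2})$;
\item Minimization of this energy over the set, and vanishing of the penalties at the minimum;
\item Transfer of the minimality to all admissible variations.
\end{enumerate}

The main difficulty is in step 1, where the attractive nature of gravity is not enough. A cluster at distance $R$ lowers the value of $|\Phi|$ around its neighbor. The neighbor then swells, and its own gravitational binding weakens. This effect has the same order $1/R$ as Newton's attraction, and the opposite sign. The identity \eqref{identity} decides the competition. The integrand of $U$ is exponentially localized, and $U$ scales as the cube of the ambient value of $|\Phi|$, so the net force is always attractive. We make this precise by a gluing argument of Taubes' type \cite{JT}, with an error $O(R^{-3/2})$; see \cite{KS} for general expansions of widely separated monopoles. We then conclude by concentration-compactness \cite{Li}.

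The constants $\delta_k$ are not explicit. We do not determine the shape of the minimizers, and we do not prove nonlinear stability under the time evolution.

Section \ref{sec-prem} contains the variational settings for BPS and EYMH. Section \ref{sec-min} treats the minimization of $W$. The static solutions are constructed in Section \ref{sec-cons}. In Section \ref{sec-lim} we prove their stability and complete the proofs of both theorems. The Appendix collects the basic estimates.

\section{Preliminaries}\label{sec-prem}
\subsection{Function spaces}
Norms and adjoints are taken on Euclidean $\R^3$, and $\|\cdot\|_p$ is the $L^p$ norm. Let $D^{1,2}$ be the completion of $C_0^\infty$ under $\|\nabla y\|_2$. For functions and tensors we set
\[
Y=\{y\in D^{1,2}\ |\ \nabla y\in H^3\},\qquad Y'=(D^{1,2})^*\cap H^2 .
\]
Elements of $Y$ are bounded in $C^2$ and tend to zero at infinity. Note that $L^1\cap H^2\subset Y'$, and that $\Delta:Y\to Y'$ is an isomorphism.

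For a pair $w=(A,\Phi)$ and a $\mathfrak g$-valued field $v$, let
\[
\DD_wv=(D_1v,D_2v,D_3v,[\Phi,v]),\qquad\|v\|_w=\|\DD_wv\|_2 .
\]
Let $H_w$ be the completion of $C_0^\infty$ in this norm, with inner product $\langle\cdot,\cdot\rangle_w$. The inequalities of Kato and Sobolev give $\|v\|_6\le C\|v\|_w$ with a universal constant. Variations of $w$ are written $v=(a,\phi)=(v_1,\dots,v_4)$. For these, $\DD_w^*v=D^*a-[\Phi,\phi]$.

Near a monopole $u$, Sobolev norms of $\mathfrak g$-valued fields are defined with the covariant derivative of $u$. We set
\[
X_u=\{v\in H_u\ |\ Dv\in H^3\}.
\]
Throughout, $\mu=\sqrt\lambda\in[0,1]$. Adding $\mu^2\|\phi\|_2^2$ to the squared norms of $H_u$ and $X_u$ gives the spaces $H_{u,\mu}$ and $X_{u,\mu}$. We put $X_{u,\mu}'=H_{u,\mu}^*\cap H^2$. The matter fields will range over
\[
\cW_u=\{w=(A_w,\Phi_w)\in u+X_u\ |\ \mu(1-|\Phi_w|^2)\in L^2\}.
\]
By Lemma \ref{lem-mu}, this is an affine space $u^\mu+X_{u,\mu}$, with a base point $u^\mu$ close to $u$. All these objects are covariant under translations and under gauge transformations, that is, smooth maps $\R^3\to SO(3)$.

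\subsection{Variational settings for BPS}
For $u=(A,\Phi)\in\cM_k$ we write
\[
f=|\Phi|,\qquad\theta=D\Phi,\qquad\rho=|\theta|^2,\qquad e=\Phi/f .
\]
The Bianchi identity gives $D^*D\Phi=0$. Hence
\begin{equation}\label{poisson}
\Delta f^2=2\rho,\qquad1-f^2=\frac1{2\pi|x|}*\rho ,
\end{equation}
and in particular $f<1$.

Where $f\ne0$, the connection $\bar A=A+[De,e]$ makes $e$ parallel. It is therefore a connection on $e^\perp$, which is a Hermitian line bundle with complex structure $[e,\cdot\,]$. Its curvature is $\bar Fe$, for a closed real two-form
\begin{equation}\label{abel}
\bar F=*df+O(|De|^2).
\end{equation}
By Lemma \ref{lem-decay}, $De$ decays exponentially and $f=1-k/|x|+O(|x|^{-2})$.

For any pair $w$, let $\cB(w)=*F-D\Phi$ and
\[
\cD_wv=\big(\cB'(w)v,\,-\DD_w^*v\big)=\big(*Da-D\phi+[\Phi,a],\,-D^*a+[\Phi,\phi]\big).
\]
We use the standard Weitzenb\"ock formulas \cite{JT,T}
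\begin{equation}\label{weitz}
\cD\cD^*=\DD^*\DD+c(*F-D\Phi),\qquad\cD^*\cD=\DD^*\DD+c(*F+D\Phi).
\end{equation}
Here the components of $c(\omega)v$ are linear combinations of the brackets $[\omega_i,v_j]$ with constant coefficients.

If $u\in\cM_k$ and $w\in u+X_u$, then
\begin{equation}\label{bog}
\frac12\int_{\R^3}|F_w|^2+|D_w\Phi_w|^2\,dx=4\pi k+\frac12\|\cB(w)\|_2^2 .
\end{equation}
Indeed, $\int\langle*F,D\Phi\rangle$ is unchanged by compactly supported variations, and it is continuous on $u+H_u$ by Lemma \ref{lem-prod}.

\begin{lem}\label{lem-id}
For $u\in\cM_k$ with $k\geq1$, the identity \eqref{identity} holds and $U(u)>0$.
\end{lem}
\begin{proof}
By \eqref{poisson},
\begin{equation}\label{Wform}
W(u)=-\frac18\int(1-f^2)\rho=-\frac1{16}\int|\nabla f^2|^2 .
\end{equation}
Since $|[\Phi,\theta]|^2=f^2\rho-\frac14|\nabla f^2|^2$, we have
\[
\dv(f^2\nabla f^2)=|\nabla f^2|^2+2f^2\rho=\tfrac32|\nabla f^2|^2+2|[\Phi,\theta]|^2 .
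\]
The flux of $f^2\nabla f^2$ at infinity is $8\pi k$. Hence $\int|\nabla f^2|^2=\frac43(4\pi k-U(u))$, which is \eqref{identity}.

Suppose that $U(u)=0$. Each $\theta_i$ is parallel to $\Phi$ where $\Phi\ne0$, and vanishes in the interior of $\{\Phi=0\}$. So $[\theta_i,\theta_j]\equiv0$. The field $z=\DD_u\Phi=(\theta,0)$ is in $L^2$ and satisfies $\cD_uz=0$. Then \eqref{weitz} gives $\DD_u^*\DD_uz=0$. Hence $z=0$, contrary to $k\ge1$.
\end{proof}

The next lemma is due to Taubes \cite{T}. We include the short proof in our spaces.

\begin{lem}\label{lem-lin}
Let $u\in\cM_k$. The operator $\cD_u$ maps $H_u$ onto $L^2$ and $X_u$ onto $H^3$. Its kernel $Z_u\subset X_u$ has finite dimension. If $\Pi_u$ is the orthogonal projection of $H_u$ onto $Z_u$, then
\begin{equation}\label{coer}
\|\cD_uv\|_2^2+\|\Pi_uv\|_u^2\ge c\|v\|_u^2 .
\end{equation}
Moreover, there is a smooth family $u(s)\in\cM_k\cap(u+X_u)$, defined for small $s\in Z_u$, such that $u(s)=u+s+O(\|s\|^2)$.
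\end{lem}
\begin{proof}
By \eqref{weitz}, $\|\cD_uv\|_2^2=\|v\|_u^2+2\int\langle c(\theta)v,v\rangle$. The last form is compact on $H_u$. To see this, approximate $\theta$ in $H_u$ by compactly supported fields and use Lemma \ref{lem-prod}$(i)$. Thus $\cD_u$ has closed range and finite-dimensional kernel, and \eqref{coer} holds.

If $\psi\in L^2$ is orthogonal to the range, then $\cD_u^*\psi=0$. So $\DD_u^*\DD_u\psi=0$ by \eqref{weitz}, and $\psi=0$. The statements in $X_u$ follow from Lemma \ref{lem-prod}$(iii)$.

Finally, apply the implicit function theorem to $v\mapsto(\cB(u+v),-\DD_u^*v)$, from $X_u$ to $H^3$. The zeros of this map are smooth by ellipticity, and they lie in $\cM_k$ by \eqref{bog}.
\end{proof}

We shall use the following description of the ends of $\cM_k$.

\begin{prop}[{\cite[Proposition 3.8]{AH}}]\label{prop-AH}
Every sequence in $\cM_k$ has a subsequence $u_n$ with the following property. There are a partition $k=k_1+\dots+k_j$ with $k_i\geq1$, and points $x_n^i$ with $|x_n^i-x_n^l|\to\infty$ for $i\ne l$, such that each $u_n(\cdot+x_n^i)$ converges in $C^\infty_{\rm loc}$, after gauge transformations, to an element of $\cM_{k_i}$.
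\end{prop}

When no charge is lost, the convergence is strong.

\begin{lem}\label{lem-strong}
Let $u_n,u\in\cM_k$ and $u_n\to u$ in $C^\infty_{\rm loc}$. Then $u_n-u\to0$ in $X_u$, after gauge transformations.
\end{lem}
\begin{proof}
The densities $\rho_n$ converge pointwise to $\rho$ and have the same integral, so they converge in $L^1$. Hence Lemma \ref{lem-decay} holds on $\{|x|\ge R_0\}$ with constants independent of $n$.

On the sphere $|x|=R_0+1$, let $\gamma_n$ be the shortest rotation taking $e$ to $e_n$. Extend $\gamma_n$ to $\{|x|\ge R_0\}$ so that it intertwines the parallel transports of $\bar A$ and $\bar A_n$ along rays. Then $\gamma_n\to1$ in $C^\infty_{\rm loc}$. We may therefore modify $\gamma_n$ in $\{|x|<R_0+1\}$ so that it extends to $\R^3$ and still tends to $1$.

In the new gauge, on $\{|x|\ge R_0+1\}$, we have $e_n=e$ and $\bar A_n=\bar A+b_ne$. The real one-form $b_n$ has no radial component, and $db_n=\bar F_n-\bar F$. By \eqref{abel} and Lemma \ref{lem-decay}, $|\nabla^jdb_n|\le C_j|x|^{-3-j}$. Integration along rays gives $|\nabla^jb_n|\le C_j|x|^{-1-j}$. Now
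\[
u_n-u=\big(b_ne,\,(f_n-f)e\big)+O(\exp(-c|x|)),
\]
with the same bound for the derivatives of the remainder. Also $u_n-u\to0$ in $C^\infty_{\rm loc}$. The claim follows by dominated convergence.
\end{proof}

\subsection{Variational settings for EYMH}\label{sec-EYMH}
We write $N=1+n$ and $g=g_0+h$, with $n,h$ small in $Y$. We have
\[
R_g\sqrt{\det g}=\dv\mathcal U+\mathcal Q,\qquad
\mathcal U^l=\sqrt{\det g}\,\big(g^{ij}\Gamma^l_{ij}-g^{il}\Gamma^j_{ij}\big),
\]
where $\mathcal Q$ is a quadratic form in $\nabla h$ with coefficients smooth in $h$. If $R_g\in L^1$, the ADM mass is
\[
m(g)=\frac1{16\pi}\lim_{R\to\infty}\int_{|x|=R}\mathcal U\cdot\frac{x}{|x|}
=\frac1{16\pi}\int_{\R^3}\big(R_g\sqrt{\det g}-\mathcal Q\big)dx ;
\]
see \cite{Ch}. Note that $\mathcal U=\dv h-\nabla\tr h+O(|h||\nabla h|)$. By Hardy's inequality, the flux of the remainder tends to zero along a sequence of spheres. So this is the usual mass.

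For $w\in\cW_u$ we use the Hamiltonian of Regge and Teitelboim \cite{RT},
\[
I(n,h,w)=\frac1{2\kappa}\int_{\R^3}\big(\nabla n\cdot\mathcal U-N\mathcal Q\big)dx+\int_{\R^3}N\cL(g,w)\,dV_g .
\]
Up to a divergence, it is the negative of the action of (EYMH) per unit time. Its critical points are therefore static solutions. The functional is affine in $n$, and $\partial_nI=0$ is the constraint \eqref{constraint}. If $R_g\in L^1$, an integration by parts gives
\begin{equation}\label{massI}
\frac{8\pi}\kappa m(g)=I(n,h,w)+\frac1{2\kappa}\int_{\R^3}N\big(R_g-2\kappa\cL\big)dV_g .
\end{equation}

The functional is invariant under compactly supported diffeomorphisms and gauge transformations. Hence, at every configuration,
\begin{equation}\label{noether}
I'(n,h,w)\,p=0\qquad\text{for }p=\big(L_\eta n,\ L_\eta g,\ L_\eta w+\DD_w\xi\big),\quad\eta,\xi\in C_0^\infty .
\end{equation}
Here $\eta$ is a vector field, $L_\eta$ is the Lie derivative, and $\xi$ is $\mathfrak g$-valued. We call such $p$ a \emph{gauge direction}.

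Let $Bh=\dv h-\frac12\nabla\tr h$. The linearized Ricci tensor at $g_0$ is $-\frac12\Delta h+\frac12L_{Bh}g_0$. Therefore the Hessian at zero of $\frac12\int(\nabla n\cdot\mathcal U-N\mathcal Q)+\frac14\|Bh\|_2^2$ is the quadratic form
\[
L_0[n,h]=\frac14\|\nabla h\|_2^2-\frac18\|\nabla\tr h\|_2^2+\int\nabla n\cdot(\dv h-\nabla\tr h).
\]
We denote a quadratic form and its symmetric operator by the same letter.

\begin{lem}\label{lem-grav}
The operator $L_0:Y\to Y'$ is an isomorphism, and
\begin{equation}\label{gravpos}
L_0[0,h]\ge c\|\nabla h\|_2^2-C\|\partial_i\partial_jh_{ij}-\Delta\tr h\|^2_{(D^{1,2})^*}.
\end{equation}
Let $u\in\cM_k$ and $\ell(n,h)=\int n\rho$. Then the $n$-component of $-L_0^{-1}\ell$ is $\varphi=-\frac14(1-f^2)$, and
\[
-\tfrac12\ell(L_0^{-1}\ell)=W(u).
\]
\end{lem}
\begin{proof}
Write $h=h^\circ+\frac13(\tr h)g_0$. Then $L_0[0,h]=\frac14\|\nabla h^\circ\|_2^2-\frac1{24}\|\nabla\tr h\|_2^2$, and
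\[
\partial_i\partial_jh_{ij}-\Delta\tr h=\partial_i\partial_jh^\circ_{ij}-\tfrac23\Delta\tr h .
\]
For a unit vector $\omega$ we have $|h^\circ(\omega,\omega)|^2\le\frac23|h^\circ|^2$. So if the last display vanishes, then $\|\nabla\tr h\|_2^2\le\frac32\|\nabla h^\circ\|_2^2$ and $L_0[0,h]\ge\frac3{16}\|\nabla h^\circ\|_2^2$. This holds frequency by frequency, and it implies \eqref{gravpos}.

The symbol of $L_0$ is homogeneous of degree two. A null vector $(n,h)$ of the symbol satisfies the linearized constraint, by the $n$-equation. So $h=0$ by the preceding inequality, and then $n=0$ by the $h$-equation. Thus the symbol is invertible, and $L_0$ is an isomorphism.

By \eqref{poisson}, $\Delta\varphi=\rho/2$. Take $n=\varphi$ and $h=-2\varphi g_0-2\nabla^2\Delta^{-1}\varphi$. Then $Bh=0$ and $\partial_i\partial_jh_{ij}-\Delta\tr h=2\rho$. Moreover, the linearized Einstein tensor of $h$ equals $\nabla^2n-(\Delta n)g_0$. These are the equations $L_0(n,h)=-\ell$. Finally, $\frac12\int\varphi\rho=W(u)$ by \eqref{Wform}.
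\end{proof}

\section{Existence of minimizers for the Newtonian self-energy}\label{sec-min}
We first show that two distant monopoles always attract each other.

\begin{prop}\label{prop-glue}
Let $u_i\in\cM_{k_i}$ with $k_i\ge1$, $i=1,2$. For large $R$ there is $u_R\in\cM_{k_1+k_2}$ such that
\[
U(u_R)=U(u_1)+U(u_2)-\frac3R\big(k_2U(u_1)+k_1U(u_2)\big)+O(R^{-3/2}).
\]
\end{prop}
\begin{proof}
Choose points with $|x_1-x_2|=R$, and put
\[
\nu_1=1-k_2/R,\qquad\nu_2=1-k_1/R,\qquad r=R^{1/5}.
\]
Let $(A_i,\Phi_i)(x)=\nu_iu_i(\nu_i(x-x_i))$. This pair solves $*F=D\Phi$, and its value of $U$ is $\nu_i^3U(u_i)$. We denote its associated objects by $f_i,e_i,\bar A_i,\bar F_i$. By Lemma \ref{lem-decay},
\[
f_i=\nu_i-\frac{k_i}{|x-x_i|}+O(|x-x_i|^{-2}).
\]

\noindent{\bf Step 1.} \emph{An approximate solution $w$.}

On $B(x_1,3r)$ we have $|\bar F_2|+|\nabla f_2|\le CR^{-2}$. So $\bar F_2=db_2$ there, with $|b_2|\le CrR^{-2}$. The function $\beta_2=f_2-\nu_2+k_2/R$ also satisfies $|\beta_2|\le CrR^{-2}$. Let $\chi$ be a cutoff with $\chi=0$ on $B(x_1,r)$, $\chi=1$ outside $B(x_1,2r)$, and $|\nabla\chi|\le C/r$. On $B(x_1,3r)$ we set
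\[
A=A_1+\chi\,(\bar A_1-A_1+b_2e_1),\qquad\Phi=\Phi_1+\chi\beta_2e_1 .
\]
We make the same definition on $B(x_2,3r)$, with the indices exchanged.

Outside the two balls $B(x_i,2r)$, we take the bundle $\R e\oplus(e_1^\perp\otimes_{\mathbb C}e_2^\perp)$. We give it the connection for which $e$ is parallel and which is $\bar A_1\otimes\bar A_2$ on the second summand. There we set
\[
\Phi=\Big(f_1+f_2-\nu_2+\frac{k_2}R\Big)e=\Big(f_1+f_2-\nu_1+\frac{k_1}R\Big)e .
\]
Trivialize $e_2^\perp$ over $B(x_1,3r)$ so that its connection form is $b_2$, and do likewise near $x_2$. Then the definitions agree on the overlaps. The resulting $SO(3)$-bundle over $\R^3$ is trivial, so we obtain a pair $w=(A,\Phi)$.

The fields $\Phi$, $F$ and $D\Phi$ are bounded uniformly in $R$, and $|\Phi|\to1$ at infinity. The flux of $\bar F_1+\bar F_2$ through a large sphere is $4\pi(k_1+k_2)$, so the charge is $k_1+k_2$.

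The error $\cB(w)$ vanishes on $B(x_i,r)$. It is $O(R^{-2})$ on the annuli $r\le|x-x_i|\le2r$. By \eqref{abel}, it is $O(\sum_i\exp(-c|x-x_i|))$ elsewhere. Therefore
\begin{equation}\label{err}
\|\cB(w)\|_{6/5}+\|\cB(w)\|_2\le CR^{-2}r^{5/2}=CR^{-3/2}.
\end{equation}
The field $[\Phi,D\Phi]$ equals that of $(A_i,\Phi_i)$ on $B(x_i,r)$. It is exponentially small on the annuli, and it vanishes elsewhere. Hence
\begin{equation}\label{Uapp}
U(w)=\nu_1^3U(u_1)+\nu_2^3U(u_2)+O(\exp(-cr)).
\end{equation}

\noindent{\bf Step 2.} \emph{Correction to an exact solution.}

All constants in this step are independent of $R$. By \eqref{err}, $\|\cB(w)\|_{3/2}$ is small. So the first formula in \eqref{weitz} gives $\|\cD_w^*\psi\|_2^2\ge\frac12\|\psi\|_w^2$.

For $y\in L^{6/5}\cap L^2$, the Lax-Milgram theorem yields $\psi\in H_w$ with $\cD_w\cD_w^*\psi=y$. The field $Sy=\cD_w^*\psi$ satisfies $\|Sy\|_2\le C\|y\|_{6/5}$. The second formula in \eqref{weitz} gives $\|Sy\|_w^2\le\|y\|_2^2+C\|Sy\|_2^2$. Thus
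\[
\|Sy\|_2+\|Sy\|_w\le C(\|y\|_{6/5}+\|y\|_2).
\]
We have $\cB(w+v)=\cB(w)+\cB'(w)v+q(v,v)$ with $|q(v,v')|\le C|v||v'|$. By interpolation between $L^2$ and $L^6$,
\[
\|q(v,v')\|_{6/5}+\|q(v,v')\|_2\le C(\|v\|_2+\|v\|_w)(\|v'\|_2+\|v'\|_{w}).
\]
Hence $v\mapsto-S(\cB(w)+q(v,v),0)$ is a contraction on a small ball. Its fixed point satisfies
\[
\cB(w+v)=0,\qquad\DD_w^*v=0,\qquad\|v\|_2+\|v\|_w\le CR^{-3/2}.
\]
By local elliptic estimates, $v$ is smooth and tends to zero at infinity. So $u_R=w+v$ has finite energy and belongs to $\cM_{k_1+k_2}$.

\noindent{\bf Step 3.} \emph{The value of $U$.}

The covariant derivative of the Higgs field of $u_R$ is $D\Phi+\theta'$, where $\theta'=D\phi-[\Phi,a]+[a,\phi]$. Thus $\|\theta'\|_2\le CR^{-3/2}$. Since $|\Phi+\phi|\le1$ and $D\Phi$ is bounded,
\[
\big\|[\Phi+\phi,D\Phi+\theta']-[\Phi,D\Phi]\big\|_2\le C(\|\theta'\|_2+\|\phi\|_2)\le CR^{-3/2}.
\]
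Together with \eqref{Uapp}, this proves the proposition.
\end{proof}

\begin{prop}\label{prop-min}
For every $k\ge1$, the infimum $U_k$ is attained, and
\begin{equation}\label{sub}
U_k<U_{k_1}+\dots+U_{k_j}
\end{equation}
for every partition of $k$ with $j\ge2$ parts. Moreover, there is $\eta_k>0$ such that the set
\[
\cK=\{u\in\cM_k\ |\ U(u)\le U_k+\eta_k\}
\]
is compact in the following sense. After translations and gauge transformations, every sequence in $\cK$ has a subsequence which converges in $X_u$ to some $u\in\cK$.
\end{prop}
\begin{proof}
We argue by induction on $k$. Suppose that the statement holds for all smaller charges. Apply Proposition \ref{prop-glue} to minimizers of charges $l$ and $k-l$. Since $U>0$, we get $U_k<U_l+U_{k-l}$. With the induction hypothesis, this gives \eqref{sub}.

Choose $\eta_k>0$ smaller than all the differences between the two sides of \eqref{sub}. For $k=1$, take $\eta_1=1$. Apply Proposition \ref{prop-AH} to a sequence $u_n\in\cK$. The integrand of $U$ is nonnegative, so Fatou's lemma on disjoint balls gives
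\[
U_k+\eta_k\ge\liminf_{n\to\infty}U(u_n)\ge U_{k_1}+\dots+U_{k_j}.
\]
This forces $j=1$. By Lemma \ref{lem-strong} the convergence is strong, and $U$ is continuous on $u+X_u$ by Lemma \ref{lem-prod}. Applying this to a minimizing sequence shows that $U_k$ is attained.
\end{proof}

\section{Construction of static solutions near the set of minimizers}\label{sec-cons}
We fix $k$ and the set $\cK$ of Proposition \ref{prop-min}, and we put
\[
\ve=\sqrt\kappa,\qquad\ve_*=\ve+\mu^{1/2}.
\]

The constants below are independent of $\ve$, $\mu$ and $u\in\cK$. The uniformity in $u$ is seen as follows. By Lemma \ref{lem-prod}, the spaces attached to a monopole $u'$ near $u$ in $X_u$ coincide with those of $u$, with nearly equal norms. The surjective Fredholm operators $\cD_{u'}$, and hence their kernels, depend smoothly on $u'\in u+X_u$. So each estimate at $u$ persists near $u$. It is then uniform on $\cK$ by Proposition \ref{prop-min}.

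For $u\in\cK$, let $z_1,\dots,z_d$ be an orthonormal basis of $Z_u$. Define
\[
P(u;h,w)=\Big(\frac{Bh}{\sqrt{2\kappa}},\ \DD_u^*(w-u),\ \big(\langle z_j,w-u\rangle_u\big)_{j=1}^d\Big)\in L^2\times L^2\times\R^d .
\]
The first two components fix the coordinates and the gauge. The third fixes the position along $\cM_k$. We study the penalized functional
\[
J_u=I(n,h,w)+\tfrac12\|P(u;h,w)\|^2
\]
in the rescaled variables
\[
(n,h,w)=(\ve\tilde n,\,\ve\tilde h,\,u^\mu+v),\qquad y=(\tilde n,\tilde h,v)\in\mathbb X=Y\times X_{u,\mu}.
\]
We also write $\mathbb H=D^{1,2}\times H_{u,\mu}$ and $\mathbb X'=Y'\times X'_{u,\mu}$.

\begin{prop}\label{prop-red}
There is $r_0>0$ such that the following holds for small $\ve_*$ and all $u\in\cK$. The functional $J_u$ has exactly one critical point $y_u$ with $\|y_u\|_{\mathbb X}\le r_0$. It satisfies $\|y_u\|_{\mathbb X}\le C\ve_*$, and its value $\cF(u)=J_u(y_u)$ satisfies
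\begin{equation}\label{expand}
\cF(u)=4\pi k+\kappa W(u)+O(\kappa^{3/2}+\lambda^{1/2}).
\end{equation}
The function $\cF$ is invariant under translations and gauge transformations, and it is continuous for convergence in $X_u$. If $U(u)<U_k+\eta_k$, the critical point depends smoothly on $s$ along the family $u(s)$ of Lemma \ref{lem-lin}.
\end{prop}
\begin{proof}
{\bf Step 1.} \emph{The gradient $J_u'$ is a smooth map from a ball of $\mathbb X$ to $\mathbb X'$, with uniformly bounded derivatives.}

With $\tilde y=(\tilde n,\tilde h)$ and $\Psi=(F_w,\,D_w\Phi_w,\,\mu(1-|\Phi_w|^2))$, we have
\[
I=\int\mathcal C_0(\ve\tilde y)[\nabla\tilde y,\nabla\tilde y]\,dx+\int\mathcal C_1(\ve\tilde y)[\Psi,\Psi]\,dx .
\]
The quadratic forms $\mathcal C_0,\mathcal C_1$ depend smoothly on their argument. By Lemmas \ref{lem-prod} and \ref{lem-mu}, $v\mapsto\Psi$ is a quadratic polynomial from $X_{u,\mu}$ to $H^3$ with bounded coefficients. Its derivative $\Psi'(v)$ is a first order operator, bounded from $H_{u,\mu}$ to $L^2$.

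The $\tilde y$-gradient of $I$ is the sum of the divergence of an $H^3$ field and an element of $L^1\cap H^3$. So it lies in $Y'$. The $v$-gradient is $2\Psi'(v)^*\mathcal C_1\Psi$, which lies in $X'_{u,\mu}$. These expressions are built from bounded multilinear maps and from composition with smooth functions of $\ve\tilde y\in Y$. The penalty is a quadratic polynomial whose gradient has the same mapping properties. This proves the claim.

\noindent{\bf Step 2.} \emph{Expansion at $y=0$.}

A monopole has no stress. Indeed, with $b=*F$, the spatial stress tensor is
\[
\langle\theta_i,\theta_j\rangle-\langle b_i,b_j\rangle+\tfrac12(|b|^2-|\theta|^2)\delta_{ij}=0 .
\]
By this fact, \eqref{bog} and Lemma \ref{lem-mu},
\begin{equation}\label{at0}
J_u(0)=4\pi k+O(\mu),\qquad J_u'(0)=\big(\ve\ell+O(\ve\mu^{1/2}),\ O(\mu^{1/2})\big)\quad\text{in }Y'\times X'_{u,\mu},
\end{equation}
with $\ell$ as in Lemma \ref{lem-grav}. Likewise,
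\begin{equation}\label{hess}
\|J_u''(y)-L\|_{\mathbb X\to\mathbb X'}\le C(\ve_*+\|y\|_{\mathbb X}),
\end{equation}
where $L=L_0\oplus L_1$ and
\[
L_1[v]=\|\cD_uv\|_2^2+\|\Pi_uv\|_u^2+2\mu^2\|\langle\Phi,\phi\rangle\|_2^2 .
\]
We have $\|\phi\|_2\le C(\|\langle\Phi,\phi\rangle\|_2+\|v\|_u)$, because $f\geq1/2$ outside a ball. So \eqref{coer} shows that $L_1$ is coercive on $H_{u,\mu}$, uniformly in $\mu$. By \eqref{weitz} and Lemma \ref{lem-prod}$(iii)$, $L_1:X_{u,\mu}\to X'_{u,\mu}$ has a uniformly bounded inverse. By Lemma \ref{lem-grav}, so does $L:\mathbb X\to\mathbb X'$.

\noindent{\bf Step 3.} \emph{The critical point.}

By \eqref{at0} and \eqref{hess}, the map $y\mapsto y-L^{-1}J_u'(y)$ is a contraction of a ball of fixed radius $r_0$. Its fixed point is
\begin{equation}\label{yu}
y_u=-L^{-1}J_u'(0)+O(\ve_*^2).
\end{equation}
Taylor's formula and the block form of $L$ give
\[
\cF(u)=J_u(0)-\tfrac12J_u'(0)\big(L^{-1}J_u'(0)\big)+O(\ve_*^3)
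=4\pi k-\tfrac12\ve^2\ell(L_0^{-1}\ell)+O(\ve^3+\mu).
\]
This is \eqref{expand}, by Lemma \ref{lem-grav}. The invariance of $\cF$ follows from uniqueness.

If $u'\in\cK$ is close to $u$ in $X_u$, then $\cW_{u'}=\cW_u$. On this fixed space, $J_{u'}$ differs from $J_u$ only through the penalty, which depends smoothly on $u'$. The implicit function theorem continues the critical point of $J_u$ smoothly in $u'$. By \eqref{equiv}, the continued point lies in the uniqueness ball of $J_{u'}$. This proves the remaining assertions.
\end{proof}

The next lemma shows that the penalties can be removed by moving along $\cM_k$ and along gauge directions. We use it both for existence and for stability. Along $u(s)$ we choose the basis $z_j$ smoothly, and we identify $s\in Z_u$ with a vector in $\R^d$.

\begin{lem}\label{lem-dense}
Let $u\in\cK$, and let $(n,h,w)$ correspond to $y_u$. Let $dP$ be the derivative of the map $(s,n,h,w)\mapsto P(u(s);h,w)$ at this point, with $s=0$. If $\ve_*$ is small, the vectors $dP[\dot s,p]$, with $\dot s\in\R^d$ and $p$ a gauge direction, are dense in $L^2\times L^2\times\R^d$.
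\end{lem}
\begin{proof}
Let $(\zeta,\sigma,b)$ be orthogonal to all these vectors. Put $z=\sum_jb_jz_j$ and $v'=w-u$. Then $\|v'\|_{X_u}\le C\ve_*$.

By \eqref{weitz}, the field $\hat z=\DD_u^*\DD_uz=-2c(\theta)z$ satisfies $\|\hat z\|_2\le C|b|$. The directions with $\eta=0$ and $\dot s=0$ give
\[
\int\langle\sigma,\DD_u^*\DD_w\xi\rangle+\int\langle\hat z,\DD_w\xi\rangle=0\qquad\text{for all }\xi\in C_0^\infty .
\]
Thus $D^*D\sigma\in H^{-1}$, and elliptic regularity gives $\sigma\in H^1$. We may then integrate by parts and take $\xi=\sigma$. Since $\|\DD_w\sigma-\DD_u\sigma\|_2\le C\ve_*\|\sigma\|_u$ by Lemma \ref{lem-prod}, we obtain
\begin{equation}\label{sig}
\|\sigma\|_u\le C|b| .
\end{equation}

Next take $\dot s=b$ and $p=0$. Since $\DD_u^*z=0$,
\[
dP[b,0]=\Big(0,\ -\sum_{i=1}^4[z_{(i)},v'_i],\ -b+O(\ve_*|b|)\Big),
\]
where $z_{(i)}$ are the four components of $z$. The trilinear estimate in Lemma \ref{lem-prod}$(i)$ now gives $|b|^2\le C\ve_*|b|(|b|+\|\sigma\|_u)$. With \eqref{sig}, we get $b=0$ and $\sigma=0$.

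It remains that $\int\zeta\cdot B(L_\eta g)=0$ for all $\eta\in C_0^\infty$. We have $B(L_\eta g)=\Delta\eta+B(L_\eta h)$, and $h$ is small in $C^2$. So $\zeta\in L^2$ solves a uniformly elliptic system, and $\zeta\in H^2$. Taking $\eta=\zeta$, we find
\[
\|\nabla\zeta\|_2^2\le C\|\nabla\zeta\|_2\|L_\zeta h\|_2\le C\big(\|h\|_\infty+\|\nabla h\|_3\big)\|\nabla\zeta\|_2^2 .
\]
Hence $\zeta=0$.
\end{proof}

\begin{prop}\label{prop-sol}
There is $\delta>0$ such that the following holds for $0<\kappa\le\delta$ and $0\le\lambda\le\delta\kappa^2$. The function $\cF$ attains its minimum on $\cK$ at a monopole $u$ with
\begin{equation}\label{nearmin}
U(u)\le U_k+C(\kappa^{1/2}+\lambda^{1/2}/\kappa)<U_k+\eta_k .
\end{equation}
The fields $(n,h,w)$ corresponding to $y_u$ satisfy $P(u;h,w)=0$. They define a smooth, static, asymptotically flat solution of \textup{(EYMH)} of charge $k$, with $8\pi m/\kappa=\cF(u)$.
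\end{prop}
\begin{proof}
The minimum exists by Propositions \ref{prop-min} and \ref{prop-red}. Comparing it with the value of $\cF$ at a minimizer of $U$, and using \eqref{identity} and \eqref{expand}, we get \eqref{nearmin}. Hence $u(s)\in\cK$ for small $s$, and $s\mapsto\cF(u(s))$ has a local minimum at $s=0$.

Since $y_u$ is critical for $J_u$, the vanishing of the derivative in $s$ means that $\langle P,dP[\dot s,0]\rangle=0$. Gauge directions belong to $\mathbb H$, so we can test the equation $J_u'(y_u)=0$ with them. By \eqref{noether}, this gives $\langle P,dP[0,p]\rangle=0$. Lemma \ref{lem-dense} now implies $P=0$. Therefore $I'(n,h,w)=0$, and the fields solve (EYMH).

The equations have the form
\[
\Delta_gN=NQ_1,\qquad\Ric_g=N^{-1}\nabla_g^2N+Q_2,
\]
together with the equations for $w$, where $Q_1$ and $Q_2$ are quadratic in $\Psi$. Under the conditions $Bh=0$ and $\DD_u^*(w-u)=0$, they are elliptic for $N$, $h$ and $w$ in turn. Elliptic regularity, applied repeatedly in this order, shows that the fields are smooth.

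We have $n,h\in Y$ and $\Psi\in H^3$, and $w-u$ tends to zero at infinity. So the solution is asymptotically flat and has charge $k$. The formula for its mass follows from \eqref{constraint} and \eqref{massI}.
\end{proof}

\section{Stability and Newtonian limit}\label{sec-lim}
In this section $u$ and $(n,h,w)$ are given by Proposition \ref{prop-sol}. Admissible variations are $C^2$ curves $(h_\tau,w_\tau)$ in $Y\times\cW_u$ which satisfy \eqref{adm}. There are many of them. The linearization of \eqref{constraint} in $\tr h$ is an isomorphism from $Y$ to $Y'$, so $w$ and the trace-free part of $h$ can be varied freely.

\begin{prop}\label{prop-stab}
If $\delta$ is small, the solution of Proposition \ref{prop-sol} is stable.
\end{prop}
\begin{proof}
All second derivatives below are taken at the solution. We say that a variation $\dot y$ is \emph{constrained} if $I''[\dot y,(n',0,0)]=0$ for all $n'\in Y$. This is the linearization of \eqref{constraint}. The penalty does not involve $n$, so $I''$ can be replaced by $J_u''$ in this definition.

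\noindent{\bf Step 1.} \emph{$J_u''[\dot y,\dot y]\ge0$ for every constrained $\dot y\in\mathbb X$.}

The Riesz map $\mathcal R$ of $\mathbb H$ restricts to an isomorphism $\mathbb X\to\mathbb X'$ with uniform bounds, by Lemma \ref{lem-prod}$(iii)$. The operator $\mathcal R^{-1}(J_u''-L)$ is symmetric for the inner product of $\mathbb H$. By \eqref{hess}, it has norm $O(\ve_*)$ on $\mathbb X$. So Lemma \ref{lem-lax} gives
\begin{equation}\label{weak}
\big|(J_u''-L)[y,y']\big|\le C\ve_*\|y\|_{\mathbb H}\|y'\|_{\mathbb H}.
\end{equation}

The functional $J_u$ is affine in $n$. Hence deleting the $n$-component of $\dot y$ changes neither the constraint nor the value $J_u''[\dot y,\dot y]$. So let $\dot y=(0,\dot h,\dot v)$, in the rescaled variables. The constraint and \eqref{weak} give
\[
\|\partial_i\partial_j\dot h_{ij}-\Delta\tr\dot h\|_{(D^{1,2})^*}\le C\ve_*\|\dot y\|_{\mathbb H}.
\]
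By \eqref{gravpos}, the coercivity of $L_1$, and \eqref{weak} again, $J_u''[\dot y,\dot y]\ge(c-C\ve_*)\|\dot y\|^2_{\mathbb H}\ge0$.

\noindent{\bf Step 2.} \emph{For every constrained $\dot y$ and every $\dot s$,}
\begin{equation}\label{joint}
I''[\dot y,\dot y]+\|dP[\dot s,\dot y]\|^2\ge0 .
\end{equation}

Consider $\mathcal J(s,y)=I+\frac12\|P(u(s);\cdot)\|^2$ on the fixed space $\R^d\times\mathbb X$. Since $P=0$ at the solution, the left side of \eqref{joint} is the Hessian of $\mathcal J$ in the direction $(\dot s,\dot y)$.

Let $y(s)$ be the critical point of $\mathcal J(s,\cdot)$, and write $\dot y=y'(0)\dot s+y_1$. Differentiating $\partial_y\mathcal J(s,y(s))=0$ shows that $(\dot s,y'(0)\dot s)$ is orthogonal to $\{0\}\times\mathbb X$ for this Hessian. In particular $y'(0)\dot s$ is constrained, and so is $y_1$. It also follows that the left side of \eqref{joint} equals
\[
\frac{d^2}{d\tau^2}\Big|_{\tau=0}\cF(u(\tau\dot s))+J_u''[y_1,y_1].
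\]
The first term is nonnegative because $u$ minimizes $\cF$. The second is nonnegative by Step 1.

\noindent{\bf Step 3.} \emph{Removal of the penalty.}

The solution is smooth, so its gauge directions $p$ lie in $\mathbb X$. Differentiating \eqref{noether} at the critical point gives $I''[p,\cdot\,]=0$. Therefore $\dot y+p$ is constrained whenever $\dot y$ is, and it has the same value of $I''$. By Lemma \ref{lem-dense}, we can choose $\dot s$ and $p$ so that $\|dP[\dot s,\dot y+p]\|$ is as small as we like. Then \eqref{joint} implies that $I''[\dot y,\dot y]\ge0$ for every constrained $\dot y$.

Now let $(h_\tau,w_\tau)$ be an admissible variation, and keep $n$ fixed. The density $(R_{g_\tau}-2\kappa\cL)\sqrt{\det g_\tau}$ is nonnegative and vanishes at $\tau=0$. Its derivative at $\tau=0$ is therefore zero, so the tangent vector $\dot y$ of the curve is constrained. By \eqref{massI} and $I'=0$,
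\[
\frac{8\pi}\kappa m(g_\tau)\ge I(n,h_\tau,w_\tau)=\frac{8\pi}\kappa m(g)+\frac{\tau^2}2I''[\dot y,\dot y]+o(\tau^2).
\]
This proves stability.
\end{proof}

\begin{prop}\label{prop-sph}
If $k\geq2$, no monopole in $\cM_k$ has a spherically symmetric energy density.
\end{prop}
\begin{proof}
Suppose that $\rho$ is radial. By \eqref{poisson}, $f^2$ is radial and subharmonic, and hence nondecreasing in $|x|$. Monopoles are real analytic in suitable local gauges \cite[Chapter V]{JT}, so $\Phi\ne0$ for $x\ne0$. Since the degree is not zero, $\Phi(0)=0$.

Let $\Phi_d$ be the leading Taylor term of $\Phi$ at the origin, homogeneous of degree $d\geq1$. It is harmonic, because $D^*D\Phi=0$. Also $|\Phi_d|=c|x|^d$ with $c>0$. Thus $\Phi_d/c$ restricts to a harmonic map $S^2\to S^2$ of degree $\pm k$, whose differential has constant squared norm $d(d+1)$.

A harmonic map $S^2\to S^2$ is holomorphic or antiholomorphic. For $k\ge2$ it has a branch point, by the Riemann-Hurwitz formula. This is a contradiction.
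\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Part $(i)$ follows from Lemma \ref{lem-id} and Proposition \ref{prop-min}. For the solutions of Proposition \ref{prop-sol}, we have $8\pi m_k/\kappa=\min_\cK\cF$. So part $(ii)$ follows from \eqref{identity} and \eqref{expand}.

Let $\kappa\to0$ and $\lambda/\kappa^2\to0$. By \eqref{nearmin}, the monopoles $u$ form a minimizing sequence for $U$. By Proposition \ref{prop-min}, they converge to a minimizer $u_\infty$, up to translations, gauge transformations and a subsequence. We have $\|w-u\|_{X_u}\le C\ve_*$ and $\|h\|_Y\le C\ve\ve_*$. Moreover, \eqref{at0}, \eqref{yu} and Lemma \ref{lem-grav} give
\[
n=\ve\tilde n=-\frac\kappa4(1-f^2)+O(\kappa^{3/2})\quad\text{in }Y,
\]
where $f$ belongs to $u$. This proves part $(iii)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Existence and part $(i)$ are Propositions \ref{prop-sol} and \ref{prop-stab}. We choose $\delta_k$ decreasing in $k$, so that the solutions of lower charge exist too. By Theorem \ref{thm2}$(ii)$,
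\[
\frac{8\pi}{\kappa^2}\Big(\sum_im_{k_i}-m_k\Big)=\frac1{12}\Big(\sum_iU_{k_i}-U_k\Big)+O(\kappa^{1/2}+\lambda^{1/2}/\kappa).
\]
By \eqref{sub}, the right side is positive if $\delta_k$ is small. This is part $(ii)$.

Suppose that $(iii)$ fails for a sequence of parameters with $\kappa\to0$. After translations and passing to a subsequence, $g\to g_0$ in $C^2_{\rm loc}$. Also $R_g/2\kappa=\cL\to\rho$ in $C^1_{\rm loc}$, where $\rho$ is the energy density of a monopole in $\cK$.

For each metric of the sequence, choose two Killing fields whose one-jets at the origin are orthonormal. Killing fields satisfy a linear system of ordinary differential equations along rays, whose coefficients are given by the connection and the curvature. So they converge to two independent Euclidean Killing fields. They annihilate $R_g$, and hence their limits annihilate $\rho$.

The group of Euclidean motions preserving $\rho$ is compact, because $\rho\not\equiv0$ tends to zero at infinity. It therefore fixes a point. Since its dimension is at least two, it contains all rotations about that point. This contradicts Proposition \ref{prop-sph}.
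\end{proof}

\appendix
\section{Basic estimates}
For a single monopole, the decay in the first lemma is classical \cite[Chapter IV]{JT}. We need it uniformly in families.

\begin{lem}\label{lem-decay}
Consider a subset of $\cM_k$ on which $\int_{|x|>R}\rho\to0$ uniformly as $R\to\infty$. There are $R_0,c,C_j>0$ such that every monopole in this subset satisfies, for $|x|\ge R_0$ and $j\ge0$,
\[
f\ge\tfrac12,\qquad|D^{j+1}e|\le C_j\exp(-c|x|),\qquad\Big|\nabla^j\Big(f-1+\frac k{|x|}\Big)\Big|\le C_j|x|^{-2-j}.
\]
\end{lem}
\begin{proof}
The energy is $4\pi k$ and $f\le1$. In dimension three, Uhlenbeck's theorem \cite{U} therefore gives Coulomb gauges on all balls of a fixed radius. Elliptic estimates then bound each $D^j\theta$ by a constant depending only on $j$ and $k$. By interpolation and \eqref{poisson}, the quantities $\theta$, $D\theta$ and $1-f$ tend to zero uniformly at infinity.

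Let $\varpi=[\Phi,\theta]$. Applying \eqref{weitz} to $(\theta,0)\in\ker\cD_u$, and using $D^*D\Phi=0$, we get for large $|x|$
\[
-D^*D\varpi=f^2\varpi+2\sum_j[\theta_j,D_j\theta]+O(|\theta||\varpi|).
\]
The components of $\theta$ and $D\theta$ orthogonal to $\Phi$ are bounded by $C|\varpi|$ and $C(|D\varpi|+|\theta||\varpi|)$, respectively. Hence the last two terms are $o(1)(|\varpi|+|D\varpi|)$. It follows that $\Delta|\varpi|^2\ge\frac14|\varpi|^2$ for large $|x|$.

The maximum principle gives exponential decay of $|\varpi|=f^2|De|$, and interpolation gives it for the derivatives. Finally, $\Delta f=f|De|^2$, and the flux of $\nabla f$ at infinity is $4\pi k$. The expansion of the Newtonian potential gives the last estimate.
\end{proof}

\begin{lem}\label{lem-prod}
Let $u$ be a monopole.
\begin{enumerate}[$(i)$]
\item For $v,v',v''\in H_u$,
\[
\|[v,v']\|_2\le C\|v\|_u\|v'\|_u,\qquad\int|\langle v,[v',v'']\rangle|\le C\|v\|_u\|v'\|_u\|v''\|_u .
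\]
\item Elements of $X_u$ are bounded and tend to zero at infinity. Multiplication by elements of $X_u$ or $Y$ is bounded on $H^3$. Moreover,
\[
\|[\Phi,v]\|_{H^4}\le C\|v\|_{X_u},\qquad\|[v,v']\|_{H^4}\le C\|v\|_{X_u}\|v'\|_{X_u}.
\]
\item If $v\in H_u$ and $D^*Dv\in H^j$, then $\|Dv\|_{H^{j+1}}\le C(\|D^*Dv\|_{H^j}+\|v\|_u)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Omega$ be a ball outside which $f\ge1/2$, and put $|v|_*=|[\Phi,v]|+1_\Omega|v|$. The norms of $|v|_*$ in $L^2$ and $L^6$ are bounded by $C\|v\|_u$. Outside $\Omega$, the component of $v$ orthogonal to $\Phi$ is bounded by $2|v|_*$.

The bracket of two vectors parallel to $\Phi$ vanishes. Hence
\[
|[v,v']|\le C(|v||v'|_*+|v|_*|v'|).
\]
The triple product is a determinant, so it is bounded by $C|v||v'|_*|v''|_*$ plus the two similar terms. H\"older's inequality gives $(i)$.

By Lemma \ref{lem-decay}, every $D^j\theta$ lies in $L^2\cap L^\infty$. So $(ii)$ follows from $(i)$, the Leibniz rule and the Sobolev inequality.

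For $(iii)$, note that $D^*D(Dv)=D(D^*Dv)+O(|F||Dv|+|DF||v|)$, with $DF\in L^3$ and $v\in L^6$. Sum the interior estimates for $Dv$ over unit balls, and argue by induction on $j$.
\end{proof}

\begin{lem}\label{lem-mu}
Let $u=(A,\Phi)$ be a monopole. For $0<\mu\le1$, set
\[
\omega=(-\Delta+\mu^2)^{-1}\rho,\qquad\vartheta=\tfrac12(1-f^2)-\omega,\qquad u^\mu=(A,\Phi^\mu)=(A,(1+\vartheta)\Phi),
\]
and set $u^0=u$. Then
\[
\|u^\mu-u\|_{X_u}+\mu\big\|1-|\Phi^\mu|^2\big\|_{H^3}\le C\mu^{1/2},
\]
and $\cW_u=u^\mu+X_{u,\mu}$. If $\mu$ and $\|w-u\|_{X_u}$ are small, then
\begin{equation}\label{equiv}
\|w-u^\mu\|_{X_{u,\mu}}\le C\big(\|w-u\|_{X_u}+\mu\big\|1-|\Phi_w|^2\big\|_2+\mu^{1/2}\big).
\end{equation}
\end{lem}
\begin{proof}
Let $\mu>0$. By \eqref{poisson}, the Fourier transform of $\vartheta$ is $\mu^2|\xi|^{-2}(|\xi|^2+\mu^2)^{-1}\hat\rho$, and $\hat\rho\in L^2\cap L^\infty$. Plancherel's theorem gives
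\[
\|\vartheta\|_Y\le C\mu^{1/2},\qquad\|\omega\|_2\le C\mu^{-1/2}.
\]
The first bound controls $u^\mu-u$. By the maximum principle, $0\le\vartheta\le\frac12(1-f^2)\le C/(1+|x|)$. Hence
\[
1-|\Phi^\mu|^2=2\omega+2\vartheta(1-f^2)-\vartheta^2f^2
\]
has $L^2$ norm at most $C\mu^{-1/2}$. Its gradient is bounded in $H^2$. This proves the first estimate.

Let $w=u^\mu+(a,\phi)\in u+X_u$. Then $|\Phi_w|^2-|\Phi^\mu|^2=\langle\Phi_w+\Phi^\mu,\phi\rangle$. At points where $\Phi_w$ and $\Phi^\mu$ are close to $\Phi$, we therefore have
\[
|\phi|\le C\big(\big||\Phi_w|^2-|\Phi^\mu|^2\big|+|\phi|_*\big).
\]
This holds outside a compact set, which gives the description of $\cW_u$. Under the smallness assumption it holds everywhere, which gives \eqref{equiv}.
\end{proof}

\begin{lem}[Lax \cite{La}]\label{lem-lax}
Let $X$ be a Banach space which embeds continuously in a Hilbert space $H$. Let $T:X\to X$ be bounded, and symmetric for the inner product of $H$. Then $\|Tv\|_H\le\|T\|_{X\to X}\|v\|_H$ for all $v\in X$.
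\end{lem}
\begin{proof}
By symmetry, $\|Tv\|_H^2\le\|v\|_H\|T^2v\|_H$. Iterating, we obtain
\[
\|Tv\|_H\le\|v\|_H^{1-2^{-j}}\|T^{2^j}v\|_H^{2^{-j}}\le\|v\|_H^{1-2^{-j}}(C\|v\|_X)^{2^{-j}}\|T\|_{X\to X}.
\]
Let $j\to\infty$.
\end{proof}

\end{document}
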